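\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\III}{\mathcal{I}}
\newcommand{\JJJ}{\mathcal{J}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\QQQ}{\mathcal{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Witt}{\mathrm{W}}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\height}{ht}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
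\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\title[Intersection numbers and order of contact]
{Noether's inequality and a sharp Nullstellensatz for Serre's intersection numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Serre's intersection multiplicity $\chi$ is now known to be positive over every regular local ring. We show that, in the same generality, it bounds the order of contact. First, $\chi$ is at least the sum of the products of the multiplicities at any number of infinitely near points along a regular curve, with equality exactly when blowing up these points separates the two subschemes. Second, for unmixed ideals $I,J$ the power $\m^\chi$ is integral over $I+J$, and we find the optimal exponent in terms of $\chi$ and the two multiplicities. In particular the length of the intersection is at most $\chi^{d}$ in dimension $d$.
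\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m,k)$ be a regular local ring of dimension $d$. For nonzero finite modules $M,N$ whose supports meet only in the closed point, Serre's intersection multiplicity \cite{Serre} is
\[
\chi(M,N)=\sum_i(-1)^i\ell\bigl(\Tor_i^R(M,N)\bigr).
\]
One has $\dim M+\dim N\le d$. If the inequality is strict, $\chi(M,N)$ vanishes by Roberts \cite{Roberts} and Gillet--Soul\'e \cite{GS}. In complementary dimensions it is nonnegative by Gabber \cite{Berthelot} and positive by a recent theorem of OpenAI \cite{OpenAI}. Ma \cite{Ma} shortened that proof, and Lau \cite{Lau} derived positivity from Gabber's construction.

More precise results depend on reduction to the diagonal. The bound $\chi(M,N)\ge e(M)e(N)$ is due to Serre in equal characteristic and to Skalit \cite{Skalit1} for unramified $R$; Caro-Tuesta \cite{CT} extends it to several factors in these cases. Over the complex numbers, intersection numbers bound separation exponents by Tworzewski \cite{Tw} and Cygan \cite{Cygan}. Koll\'ar \cite{Kollar} turned this into a Nullstellensatz for arbitrary ideals in affine space over a field. We prove two results of this kind for all regular local rings.

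\subsection*{Infinitely near points}

Let $X=\Spec R$. A \emph{regular curve} is a closed subscheme $\gamma\subseteq X$ that is the spectrum of a discrete valuation ring. It determines a sequence
\[
\cdots\to X_2\to X_1\to X_0=X,
\]
where $X_{i+1}$ is the blowup of $X_i$ at the closed point $x_i$ of the strict transform of $\gamma$. For an integral closed subscheme $Y\subseteq X$ of positive dimension, let $Y_i\subseteq X_i$ be its strict transform and $\mu_i(Y)$ the multiplicity of $Y_i$ at $x_i$. We put $\mu_i(Y)=0$ if $x_i\notin Y_i$.

\begin{theorem}\label{thm:noether}
Let $Y,Z\subseteq X$ be integral closed subschemes of positive, complementary dimensions that meet only in the closed point. For every regular curve $\gamma$ and every $n\ge1$,
\[
\chi(Y,Z)\ \ge\ \sum_{i=0}^{n-1}\mu_i(Y)\,\mu_i(Z).
\]
Equality holds if and only if $Y_n\cap Z_n=\emptyset$.
\end{theorem}

For $d=2$ this follows from Max Noether's formula. The case $n=1$ is \cite[Conjecture~1.2]{Skalit2}. In general the difference of the two sides is the intersection number of $Y_n$ and $Z_n$. Its sign is not evident, because this intersection may be improper and the tangent bundle of $X_n$ is not nef. The theorem fails for arbitrary chains of infinitely near points (Example~\ref{ex:chain}).

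\begin{proof}[Sketch of proof]
Gabber's method expresses $\chi(Y,Z)$ as a Segre number attached to a regular alteration of $Z$. This number makes sense for every subvariety $W\subseteq Y$ in place of $Y$. We split it into a main term, defined by the subscheme of length $n$ of $\gamma$, and a remainder. The main term does not change when $W$ is cut by a general hypersurface containing $\gamma$. The remainder is nonnegative, and if it vanishes for $W$, it vanishes for all hypersurface sections of $W$. This reduces the inequality and the study of equality to the case where $W$ is a curve, and there everything is computed by Hilbert--Samuel multiplicities.
\end{proof}

\subsection*{The Nullstellensatz}

An ideal is called \emph{unmixed} if all its associated primes have the same height. A bar denotes integral closure.

\begin{theorem}\label{thm:null}
Let $I,J\subseteq R$ be unmixed ideals such that $I+J$ is $\m$-primary and $\dim R/I+\dim R/J=d$. Put $\chi=\chi(R/I,R/J)$, $e_1=e(R/I)$, and $e_2=e(R/J)$. Then
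\[
\m^{s}\subseteq\overline{I+J}\qquad\text{for}\quad s=\chi-e_1e_2+\max(e_1,e_2).
\]
In particular $\m^{\chi}\subseteq\overline{I+J}$, $\m^{d\chi}\subseteq I+J$ if $d>0$, and $\ell(R/(I+J))\le\chi^d$.
\end{theorem}

Positivity says that the higher Tor modules cannot cancel the length of the intersection completely. By the last inequality, they cannot even reduce it below its $d$-th root. The exponent $s$ is optimal for every $R$ with $d\ge2$ and all possible values of $e_1,e_2,\chi$ (Example~\ref{ex:sharp}). Both theorems have versions for proper intersections of any dimension with any number of factors (Corollary~\ref{cor:several} and Theorem~\ref{thm:bezout}).

We do not know whether $\m^\chi\subseteq I+J$ holds in general; see Remark~\ref{rem:exact}.

The proof of Theorem~\ref{thm:noether} uses vanishing and de Jong's alterations, but not positivity. Theorem~\ref{thm:null} is deduced from it by making a given arc into a regular curve on a finite flat cover. One auxiliary step in this deduction uses perfectoid rings.

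\subsection*{AI disclosure}
This paper was written by an AI system.

\section{Preliminaries on multiplicity sequences}\label{sec:prelim}

Cycles on $X$ are assumed effective and of pure dimension. The multiplicities $e(\fa;W)$ and $e(W)=e(\m;W)$, the numbers $\mu_i(W)$, and $\chi$ extend to cycles by linearity. By vanishing, in complementary dimensions $\chi(M,N)$ depends only on the top-dimensional cycles of $M$ and $N$. If $f$ vanishes on no component of $W$, then $W\cdot f$ denotes its divisor on $W$.

A flat local homomorphism of regular local rings with closed fiber of finite length $m$ multiplies $\chi$ and $e(\fa;W)$ by $m$. There is one with $m=1$ whose target is complete with algebraically closed residue field. It commutes with strict transforms, preserves unmixedness, and reflects integral dependence. Hence in all our theorems we may assume that $R$ is complete and $k$ is algebraically closed.

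Fix a regular curve $\gamma$ with ideal $\p=(y_1,\ldots,y_{d-1})$, choose $t$ with $\m=\p+(t)$, and put
\[
\fa_r=\p+\m^r=\p+(t^r).
\]
Then $t$ and the $y_j/t^i$ are regular parameters at $x_i$. The ideal $\fa_r$ and the points $x_0,\ldots,x_{r-1}$ determine each other. We write $E_i$ for the exceptional divisor $\PP^{d-1}_k$ of $X_i\to X_{i-1}$ and also for its strict transforms. The closed fiber of $X_n\to X$ is the reduced divisor $E_1+\cdots+E_n$, in which only consecutive components meet.

\begin{lemma}\label{lem:sequence}
Let $W$ be a cycle of dimension $w>0$.
\begin{enumerate}
\item We have $e(\fa_r;W)=\mu_0(W)+\cdots+\mu_{r-1}(W)$.
\item We have $\mu_i(W)\le\mu_{i-1}(W)$. The inequality is strict if $W_i\cap E_i$ has a component other than $\{x_i\}$ on which the projection from $x_i$ is generically finite.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i<r$ let $D_i\subseteq X_r$ be the inverse image of $x_i$. Then $\fa_r$ defines the divisor $D=\sum D_i$, so $e(\fa_r;W)=(-1)^{w-1}\deg(D^w\cdot W_r)$ by \cite[\S4.3]{Fulton}. The same formula with $D_i$ gives $\mu_i(W)$. The mixed terms vanish because $\OOO(D_i)$ is trivial on $D_j$ for $i<j$. This proves (1).

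The projective cycle $W_i\cdot E_i$ has degree $\mu_{i-1}(W)$ and has multiplicity at least $\mu_i(W)$ at $x_i$. Its degree minus this multiplicity is the degree of its projection from $x_i$, which gives (2).
\end{proof}

Summation by parts now gives, for all $\nu_0\ge\cdots\ge\nu_{n-1}\ge0$,
\begin{equation}\label{eq:abel}
e(\fa_r;U)\ge e(\fa_r;W)\text{ for all }r\le n
\ \Longrightarrow\
\sum_{i<n}\mu_i(U)\nu_i\ge\sum_{i<n}\mu_i(W)\nu_i .
\end{equation}
The hypothesis holds for $U=W\cdot f$ if $f\in\fa_n$ and $\dim W\ge2$. We also use Chebyshev's inequality: two nonincreasing sequences of length $m$ satisfy $m\sum\mu_j\nu_j\ge\sum\mu_j\sum\nu_j$, strictly unless one of them is constant.

The next formula is the iterated form of \cite[Example~20.4.3]{Fulton}. Here $\chi(Y_n,Z_n)$ is the Euler characteristic of $\mathbf R\Gamma(X_n,\OOO_{Y_n}\otimes^{\mathbf L}\OOO_{Z_n})$.

\begin{lemma}\label{lem:blowup}
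In the situation of Theorem~\ref{thm:noether},
\[
\chi(Y,Z)=\sum_{i<n}\mu_i(Y)\mu_i(Z)+\chi(Y_n,Z_n).
\]
\end{lemma}

\begin{proof}
Put $a=\dim Y$ and $b=\dim Z$. Consider $\sigma:X_{i+1}\to X_i$ with exceptional divisor $E$, and write $G_0(E)=\mathbf Z[h]/(h^d)$ with $h$ the class of a hyperplane. We have $[\mathbf L\sigma^*\OOO_{Y_i}]=[\OOO_{Y_{i+1}}]+\eta$ for some $\eta\in G_0(E)$. Derived restriction to $E$ kills the left side, so
\[
\eta\cdot([\OOO_E(1)]-1)=[\OOO_{Y_{i+1}\cap E}]\equiv\mu_i(Y)h^b\pmod{h^{b+1}} .
\]
Hence $\eta\equiv\mu_i(Y)h^{b-1}$ modulo $h^b$. Since $[\OOO_{Z_{i+1}\cap E}]\equiv\mu_i(Z)h^a$ modulo $h^{a+1}$, we get $\chi(\eta,\OOO_{Z_{i+1}})=\mu_i(Y)\mu_i(Z)$. The classes of $\mathbf R\sigma_*\OOO_{Z_{i+1}}$ and $\OOO_{Z_i}$ differ by a multiple of the class of $x_i$, which pairs to zero with $\OOO_{Y_i}$. The projection formula now gives $\chi(Y_i,Z_i)=\mu_i(Y)\mu_i(Z)+\chi(Y_{i+1},Z_{i+1})$.
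\end{proof}

Assume now that $k$ is algebraically closed. An \emph{arc} is a local homomorphism $v:R\to V$ with $\m V\ne0$, where $V$ is a discrete valuation ring with residue field $k$ and a chosen uniformizer $\pi$. Write $v(\fa)=\ell(V/\fa V)$. Let $R^\dagger=R[T]_{(\m,T)}$, let a dagger denote base change to $R^\dagger$, and let $\fb_l$ be the kernel of the surjection $R^\dagger\to V/\pi^l$ with $T\mapsto\pi$. For a cycle $Z$ of positive dimension put
\[
\lambda_v(Z,l)=e(\fb_l;Z^\dagger).
\]
This is nondecreasing in $l$. Over a field, its differences form the Nash multiplicity sequence of Lejeune-Jalabert and Hickel \cite{LJ,Hickel}.

\begin{lemma}\label{lem:arc}
For every arc $v$,
\[
\lambda_v(Z,v(\fa_n))\ge\sum_{i<n}\bigl(v(\fa_{i+1})-v(\fa_i)\bigr)\mu_i(Z),
\]
with equality if $v(\m)$ divides $v(\fa_n)$.
\end{lemma}

\begin{proof}
Put $m=v(\m)$ and $l=v(\fa_n)$, so that $v(\fa_i)=\min(l,mi)$ for $i\le n$. We may choose $t$ with $v(t)=m$, and then a unit $u\in R^\dagger$ with $t-uT^m\in\fb_l$. The ideal $(\p,t-uT^m)$ defines a regular curve in $\Spec R^\dagger$. By Lemma~\ref{lem:sequence} the function
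\[
\psi(j)=e\bigl((\p,t-uT^m,T^j);Z^\dagger\bigr),\qquad\psi(0)=0,
\]
is concave. For $j=l$ the ideal is contained in $\fb_l$ and has colength $l$, so $\psi(l)=\lambda_v(Z,l)$. The $R$-endomorphism $T\mapsto t-uT^m$ of $R^\dagger$ is flat with closed fiber of length $m$, so
\[
\psi(mi)=m\,e((\fa_i,T);Z^\dagger)=m\,e(\fa_i;Z).
\]
The right side of the assertion is the value at $l$ of the linear interpolation of these numbers.
\end{proof}

\section{Approximation}

As in \cite{Lau}, a local ring is \emph{geometric} if it is essentially of finite type over a complete discrete valuation ring. We need the usual reduction to this case \cite{Berthelot} in a form that keeps track of finitely many multiplicities.

\begin{lemma}\label{lem:approx}
Let $R$ be complete with $k$ algebraically closed. Let $Y,Z$ be nonzero cycles of positive, complementary dimensions meeting only in the closed point, and fix finitely many $\m$-primary ideals $\fc$. For all large $c$ there are a geometric regular local ring $R^0$ of dimension $d$, an isomorphism $R^0/(\m^0)^c\cong R/\m^c$, and cycles $Y^0,Z^0$ of the same dimensions as $Y,Z$, meeting only in the closed point, such that
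\[
\chi(Y^0,Z^0)=\chi(Y,Z),\quad e(\fc^0;Y^0)=e(\fc;Y),\quad e(\fc^0;Z^0)=e(\fc;Z).
\]
Here $\m^0$ and $\fc^0$ denote the ideals of $R^0$ that correspond to $\m$ and $\fc$.
\end{lemma}

\begin{proof}
We may include $\m$ among the $\fc$. Write $R=\Lambda[[z_1,\ldots,z_d]]/(\xi)$, where $\Lambda$ is a complete discrete valuation ring and the $z_i$ generate $\m$. Let $M,N$ be modules of dimensions $a,b$ with cycles $Y,Z$ and the same supports, and let $F,G$ be finite free resolutions of them. For each $\fc$ choose a reduction $\q$ relative to $M$ with $a$ generators, and likewise $\q'$ for $N$. The complexes
\begin{equation}\label{eq:complexes}
F\otimes G,\qquad F\otimes\mathrm{Kos}(\q),\qquad G\otimes\mathrm{Kos}(\q')
\end{equation}
have homology of finite length. Choose $l$ and null-homotopies of $z_1^l,\ldots,z_d^l$ on all of them. Choose also $b$ elements of $\Ann M$ that are part of a system of parameters, together with null-homotopies on $F$, and similarly $a$ elements for $N$.

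These data solve finitely many polynomial equations modulo $\xi$. We treat $\xi$ as a further unknown. By Artin approximation \cite{Artin}, there is a solution in a local \'etale extension of $\Lambda[z]_{(\m_\Lambda,z)}$ that agrees with the given one to order $c$. This defines $R^0$ and complexes $F^0,G^0$; put $M^0=H_0(F^0)$ and $N^0=H_0(G^0)$.

For large $c$, the ring $R^0$ is regular of dimension $d$, and finitely many given systems of parameters remain systems of parameters by Nakayama's lemma. Thus the ideals of minors of the differentials do not drop in height, and $F^0,G^0$ are acyclic by the Buchsbaum--Eisenbud criterion. For the same reason $\dim M^0\le a$ and $\dim N^0\le b$. The relations $\fc^{r+1}M=\q\fc^rM$ and their analogues for $N$ persist, again by Nakayama's lemma.

For each complex $K$ in \eqref{eq:complexes}, the null-homotopies give
\[
K/(z_1^l,\ldots,z_d^l)K\simeq\bigoplus_iK[i]^{\oplus\binom di},
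\]
and the same holds over $R^0$. So the lengths of the homology modules of $K$ are determined by $K/\m^cK$, and they are preserved. The Euler characteristics of \eqref{eq:complexes} are $\chi(Y,Z)$ and the multiplicities in question. The latter are positive, so $M^0,N^0$ have dimensions $a,b$. We take their cycles for $Y^0,Z^0$.
\end{proof}

\section{Gabber's method and hypersurface sections}\label{sec:gabber}

In this section $R$ is geometric and $k$ is algebraically closed. We use intersection theory as in \cite[\S20.1]{Fulton} and write $\int$ for the degree of the zero-dimensional part of a class. A Cartier divisor also stands for its first Chern class, so an effective Cartier divisor $D$ has Segre class $(1+D)^{-1}[D]$.

\subsection{Segre classes in regular schemes}

For smooth varieties the following is contained in \cite[Example~4.2.6]{Fulton}. In mixed characteristic there need not be a local retraction of $P$ to $M$, and we lift arcs instead.

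\begin{lemma}\label{lem:segre}
Let $M\subseteq P$ be a closed immersion of regular integral schemes that are projective over a geometric local ring with residue field $k$. Let $S\subsetneq M$ be a closed subscheme supported in the closed fiber. Then
\[
s(S,M)=c(N_{M/P})\cap s(S,P).
\]
\end{lemma}

\begin{proof}
Let $\sigma:\widetilde P\to P$ be the blowup along $S$, with exceptional divisor $G$, and let $\widetilde M$ be the strict transform of $M$. Write $\III_M\OOO_{\widetilde P}=\KKK\cdot\OOO(-G)$. Then $V(\KKK)$ contains $\widetilde M$ and agrees with it outside $G$.

We claim that every closed point $z\in V(\KKK)\cap G$ lies in $\widetilde M$. Normalizing a curve through $z$ that is not contained in $G$ gives an arc $v:\OOO_{P,\sigma(z)}\to V$ centered at $z$. It satisfies $v(\III_M)>l$ for $l=v(\III_S)$. We obtain a surjection
\[
\OOO_{M,\sigma(z)}^\dagger\longrightarrow V/\pi^{l+1}.
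\]
The source is regular and the target has embedding dimension one, so this map factors through a quotient $V_1$ that is a discrete valuation ring. The resulting arc on $M$ agrees with $v$ modulo $\pi^{l+1}$. Hence the generators of $\III_S$ have the same coefficients of order $l$ along both arcs, and the arcs have the same center on $\widetilde P$. This proves the claim.

Let $r$ be the codimension of $M$. By the claim, the $r$ local equations of $V(\KKK)$ and the equation of $G$ meet properly, and the former cut out the cycle $[\widetilde M]$. Along $G$ they form a section of $N_{M/P}\otimes\OOO(-G)$. With $\zeta=c_1(\OOO(-G))$, commutativity of intersection with divisors gives
\[
G\cdot[\widetilde M]=\sum_{i=0}^rc_i(N_{M/P})\,\zeta^{r-i}[G].
\]
Multiply by $\sum_{j\ge0}\zeta^j$ and apply $\sigma_*$. The lemma follows because $\sigma_*(\zeta^j[G])=0$ for $j<r$, its dimension being larger than $\dim S$.
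\end{proof}

\subsection{The alteration}

Fix $Y,Z,\gamma,n$ as in Theorem~\ref{thm:noether} and put $b=\dim Z$. Applying \cite[Theorems~4.1 and~6.5]{deJong} to the blowup of $Z$ along $\fa_n$, we get a projective alteration $Z'\to Z$, of degree $\delta$ say, such that $Z'$ is regular and integral and $\fa_n\OOO_{Z'}$ is invertible. Its reduced closed fiber $\Sigma$ has dimension $b-1$. Embed $Z'$ into $X'=\PP^c_R$ with ideal sheaf $\III$ and normal bundle $N$ of rank $c+d-b$, and put
\[
\JJJ=\III+\fa_n\OOO_{X'} .
\]
Let $W\subseteq Y$ be an integral closed subscheme of positive dimension and $W'=\PP^c_W$. For $\KKK\in\{\III,\JJJ\}$ the scheme $V(\KKK)\cap W'$ has support $\Sigma$, and we define
\[
\alpha_\KKK(W)=\int c(N)\cap s\bigl(V(\KKK)\cap W',W'\bigr),
\qquad
\varrho(W)=\alpha_\III(W)-\alpha_\JJJ(W).
\]
These numbers are extended linearly to cycles on $Y$. In this notation, Gabber's formula reads
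\begin{equation}\label{eq:gabber}
\delta\,\chi(Y,Z)=\alpha_\III(Y).
\end{equation}
Indeed, the left side equals $\chi(\OOO_{Y'},\OOO_{Z'})$ by the projection formula and vanishing. This is unchanged by specialization to the normal cone; see \cite{Berthelot} or \cite[\S4]{Lau}. The normal cone of $Y'\cap Z'$ in $Y'$ has dimension equal to the rank of $N$. By Riemann--Roch we thus obtain the degree of its intersection with the zero section of $N$, which is $\alpha_\III(Y)$ by \cite[Proposition~6.1]{Fulton}.

\subsection{Global generation}

Let $p\ge0$ be the characteristic of $k$. Gabber shows that $N|_\Sigma$ is globally generated if $p\in\m^2$. We cannot arrange this by adjoining a root of $p$, which may change the numbers $\mu_i$, so we also use a $p$-derivation.

\begin{lemma}\label{lem:positive}
Let $B\to\Sigma$ be a projective morphism with $B$ integral, $\QQQ$ a quotient bundle of $N|_B$, and $L$ a globally generated line bundle on $B$. Then $\int c(\QQQ)\,c_1(L)^j\cap[B]\ge0$ for all $j$.
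\end{lemma}

\begin{proof}
Such numbers are nonnegative for globally generated bundles \cite[Example~12.1.7]{Fulton}, and Frobenius pullback multiplies $c_i$ by $p^i$. So it suffices to show that $N|_\Sigma$ or its Frobenius pullback is globally generated.

At a closed point $z\in\Sigma$, the fiber of $\III/\III^2$ injects into the cotangent space $\m_z/\m_z^2$ of $X'$, since $Z'$ is regular. Every derivation $\OOO_{X'}\to\OOO_{\PP^c_k}$ restricts to a section of $N|_\Sigma$. Such derivations arise from vector fields on $\PP^c_k$. After choosing a coefficient field of $R/(\m^2+pR)$, they also arise from linear forms on $\m/(\m^2+pR)$. Together these span the linear forms on $\m_z/\m_z^2$ that kill $p$. This settles the case $p\in\m^2$.

If $p\notin\m^2$, then $\Witt_2(k)$ is a quotient of $R$. Let $\varphi$ be the standard Frobenius lift on $\PP^c_{\Witt_2(k)}$ and define $\partial:\OOO_{X'}\to\OOO_{\PP^c_k}$ by $\partial f=(\varphi(f)-f^p)/p$. Then
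\[
\partial(fg)=f^p\partial g+g^p\partial f,\qquad
\partial(f+g)\equiv\partial f+\partial g\pmod{fg},\qquad \partial p=1 .
\]
Thus $\partial$ induces a Frobenius-semilinear map $\III/\III^2\to\OOO_\Sigma$, that is, a section of the Frobenius pullback of $N|_\Sigma$. At $z$ it comes from a semilinear form on $\m_z/\m_z^2$ that does not kill $p$. This section and the pullbacks of the previous ones generate.
\end{proof}

\subsection{Hypersurface sections}

The following is an analogue of Rees's formula for degree functions \cite{Rees}.

\begin{lemma}\label{lem:degree}
Assume that $\dim W\ge2$. Let $\widetilde W\to W'$ be a normalized blowup with center supported in $\Sigma$ on which $\KKK$ defines a Cartier divisor $D$. For a component $\Theta$ of $D$ put $d_\KKK(\Theta)=\int c(N)(1+D)^{-1}[\Theta]$. If $f\in\m$ does not vanish on $W$, then
\[
\alpha_\KKK(W\cdot f)=\sum_\Theta\ord_\Theta(f)\,d_\KKK(\Theta).
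\]
\end{lemma}

\begin{proof}
Write the divisor of $f$ on $\widetilde W$ as $A+\sum\ord_\Theta(f)\Theta$. Each $\Theta$ has dimension $c+\dim W-1>\dim\Sigma$ and so pushes forward to zero in $W'$. Hence $\int c(N)[\Theta]=0$, and $A$ pushes forward to $(W\cdot f)'$. Birational invariance of Segre classes gives
\[
\alpha_\KKK(W\cdot f)=\int c(N)(1+D)^{-1}(D\cdot A).
\]
Since the divisor of $f$ is principal, $D\cdot A=-\sum\ord_\Theta(f)\,D\cdot\Theta$ in the Chow group of $D$. It remains to use $-D(1+D)^{-1}=(1+D)^{-1}-1$.
\end{proof}

\begin{proposition}\label{prop:main-term}
If $\dim W\ge2$, there is an $f\in\p$ that does not vanish on $W$ and satisfies $\alpha_\JJJ(W\cdot f)=\alpha_\JJJ(W)$.
\end{proposition}

\begin{proof}
Let $\widetilde W$ be the normalized blowup of $W'$ along $\JJJ$. Then
\[
\alpha_\JJJ(W)=\sum_\Theta\ord_\Theta(\JJJ)\,d_\JJJ(\Theta).
\]
The scheme $V(\JJJ)$ is a Cartier divisor in $Z'$, so it is regularly embedded in $X'$, with a normal bundle $N_1$ of rank $c+d-b+1$. Each $\Theta$ is finite over the bundle of lines in $N_1|_\Sigma$. The elements $y_1,\ldots,y_{d-1}\in\JJJ$ define linear forms on $N_1|_\Sigma$. They are independent at every closed point $z$, being independent in $\m_z/\m_z^2$. Their common zero locus in the bundle of lines therefore has dimension
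\[
(b-1)+(c+d-b)-(d-1)=c<\dim\Theta .
\]
So some $y_j$ has order $\ord_\Theta(\JJJ)$ along $\Theta$. A general linear combination $f$ of the $y_j$ has this property for all $\Theta$, and Lemma~\ref{lem:degree} applies.
\end{proof}

\begin{proposition}\label{prop:remainder}
We have $\varrho(W)\ge0$. If $\varrho(W)=0$, then $\varrho(\Gamma)=0$ for every integral curve $\Gamma\subseteq W$.
\end{proposition}

\begin{proof}
On the normalized blowup of $W'$ along $\III\JJJ$, the ideals $\III$ and $\JJJ$ define Cartier divisors $F\ge G$ with the same support. Put $H=F-G$. On $F$, the line bundle $\OOO(F)$ is a subbundle of $N$. The quotient $\QQQ$ has total Chern class $c(N)(1+F)^{-1}$, and therefore
\[
\varrho(W)=\int c(\QQQ)(1+G)^{-1}[H].
\]
The line bundle $\OOO(-G)|_H=\JJJ\OOO/\III\OOO$ is generated by the elements of $\fa_n$. By Lemma~\ref{lem:positive}, every integral closed subscheme $B\subseteq H$ satisfies
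\begin{equation}\label{eq:signs}
\int c(\QQQ)(1+G)^{-1}[B]\ge\int c(\QQQ)[B]\ge0,
\qquad
\int c(N)(1+G)^{-1}[B]\ge0 .
\end{equation}
In particular $\varrho(W)\ge0$.

Assume that $\varrho(W)=0$ and $\dim W\ge2$, and let $\Theta$ be a component of $F$. If $\Theta\subseteq H$, then \eqref{eq:signs} gives $d_\III(\Theta)=0$ and $d_\JJJ(\Theta)\ge0$. Otherwise $H\cdot\Theta$ is an effective cycle on $H$, and
\[
d_\III(\Theta)-d_\JJJ(\Theta)=-\int c(\QQQ)(1+G)^{-1}(H\cdot\Theta)\le0 .
\]
By Lemma~\ref{lem:degree} we get $\varrho(W\cdot f)\le0$ for every $f\in\m$ not vanishing on $W$. Hence $\varrho$ vanishes on all components of $W\cdot f$. Choose $f$ vanishing on $\Gamma$ and use induction on $\dim W$.
\end{proof}

\subsection{Curves}

Let $\Gamma\subseteq Y$ be an integral curve. The closed points of its normalization define finitely many arcs $v:R\to V$, the \emph{branches} of $\Gamma$. For each of them we choose $\pi$ in the normalization and invertible at the other closed points. Then $R^\dagger\to V$ is finite, hence surjective by Nakayama's lemma.

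\begin{proposition}\label{prop:curve}
For all large $l$, with sums over the branches of $\Gamma$,
\[
\alpha_\III(\Gamma)=\delta\sum_v\lambda_v(Z,l),\qquad
\alpha_\JJJ(\Gamma)=\delta\sum_v\lambda_v(Z,v(\fa_n)).
\]
\end{proposition}

\begin{proof}
By birational invariance, $\alpha_\KKK(\Gamma)$ is the sum over the branches of
\[
\int c(N)\cap s(S,\PP^c_V),\qquad S=Z'\times_X\Spec(V/\pi^l),
\]
where $l$ is large for $\KKK=\III$ and $l=v(\fa_n)$ for $\KKK=\JJJ$. The scheme $S$ lies in two regular subschemes of $\PP^c_{R^\dagger}$: in $\PP^c_V$, with trivial normal bundle, and in $(Z')^\dagger$, with normal bundle $N$. Applying Lemma~\ref{lem:segre} twice gives
\[
c(N)\cap s(S,\PP^c_V)=c(N)\cap s(S,\PP^c_{R^\dagger})=s(S,(Z')^\dagger).
\]
Now $S$ is the inverse image of $V(\fb_l)$ under the alteration $(Z')^\dagger\to Z^\dagger$, so the last class has degree $\delta\,e(\fb_l;Z^\dagger)$.
\end{proof}

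\section{Noether's inequality}\label{sec:noether}

\begin{proposition}\label{prop:inequality}
Let $R$ be complete with $k$ algebraically closed, and let $Y,Z$ be cycles of positive, complementary dimensions meeting only in the closed point. Then $\chi(Y,Z)\ge\sum_{i<n}\mu_i(Y)\mu_i(Z)$. The inequality is strict if $Y_n\cap Z_n$ contains a closed point $x$ that lies on only one of $E_1,\ldots,E_n$.
\end{proposition}

\begin{proof}
We first express the last hypothesis numerically. Let $x\in E_i$. A regular curve through $x$ transversal to $E_i$ maps isomorphically to a regular curve $\gamma^*\subseteq X$; we mark the associated data by a star. Then $x=x_i^*$, and
\[
\fa^*_i=\fa_i,\qquad\fa^*_{i+1}\ne\fa_{i+1}\ \text{ if }i<n,\qquad\mu^*_i(Y)\mu^*_i(Z)>0 .
\]
Conversely, these conditions make $x_i^*$ a point as in the proposition. By Lemma~\ref{lem:sequence}, all the data thus depend on finitely many $\m$-primary ideals and their multiplicities. By Lemma~\ref{lem:approx} we may replace $R$ by a geometric ring, and by linearity we may then take $Y$ and $Z$ integral.

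We are now in the setting of \S\ref{sec:gabber}. Apply Proposition~\ref{prop:main-term} repeatedly, each time to all components. This gives a one-dimensional cycle $C$ with $\alpha_\JJJ(C)=\alpha_\JJJ(Y)$ and $e(\fa_r;C)\ge e(\fa_r;Y)$ for all $r$. An integral curve $\Gamma$ has $\mu_j(\Gamma)=\sum_v(v(\fa_{j+1})-v(\fa_j))$. So Proposition~\ref{prop:curve}, Lemma~\ref{lem:arc}, and \eqref{eq:abel} give
\[
\alpha_\JJJ(Y)=\alpha_\JJJ(C)\ge\delta\sum_{j<n}\mu_j(C)\mu_j(Z)\ge\delta\sum_{j<n}\mu_j(Y)\mu_j(Z).
\]
By \eqref{eq:gabber} we have $\delta\chi(Y,Z)=\alpha_\JJJ(Y)+\varrho(Y)$, and the inequality follows from Proposition~\ref{prop:remainder}.

Given $x$, choose a curve in $Y_n$ through $x$ that is not contained in $E_i$. Its image $\Gamma\subseteq Y$ has a branch $v$ centered at $x$. For $m=v(\m)$ we have
\[
v(\fa_j)=jm\ \text{ for }j\le i,\qquad v(\fa_n)=im,\qquad v(\fa^*_{i+1})>im .
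\]
Lemma~\ref{lem:arc} for $\gamma^*$, and its equality case for $\gamma$, yield
\[
\lambda_v(Z,v(\fa^*_{i+1}))\ge m\sum_{j<i}\mu_j(Z)+\mu_i^*(Z)>\lambda_v(Z,v(\fa_n)).
\]
Hence $\varrho(\Gamma)>0$ by Proposition~\ref{prop:curve}, and $\varrho(Y)>0$ by Proposition~\ref{prop:remainder}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noether}]
We may assume that $R$ is complete with $k$ algebraically closed and, passing to components, that $Y,Z$ are still integral. Let $a,b$ be their dimensions. If $Y_n\cap Z_n=\emptyset$, equality holds by Lemma~\ref{lem:blowup}. By Proposition~\ref{prop:inequality} it remains to prove strict inequality when $Y_n\cap Z_n$ contains a closed point $x$ of $B=E_i\cap E_{i+1}$.

Here $B=\PP^{d-2}_k$ with homogeneous coordinates $y_1,\ldots,y_{d-1}$, say $y_1\ne0$ at $x$. Near $x$ it is defined by $u_1=y_1/t^i$ and $u_2=t^{i+1}/y_1$. For a discrete valuation $v$ of the function field of $Y$ or $Z$ with center on $B$, the \emph{slope} $v(\p)/v(t)$ lies strictly between $i$ and $i+1$.

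For $m\ge1$ let $R^{(m)}=R[\tau]/(\tau^m-t)$, with the regular curve defined by $\p$ and the pulled back cycles $Y^{(m)},Z^{(m)}$. Since $\fa_rR^{(m)}=(\p,\tau^{mr})$, the average of $\mu_j(Y^{(m)})$ over the block $mr\le j<m(r+1)$ is $\mu_r(Y)$, and likewise for $Z$. Proposition~\ref{prop:inequality} and Chebyshev's inequality on each block give
\begin{equation}\label{eq:kummer}
m\,\chi(Y,Z)\ge\sum_{j<mn}\mu_j(Y^{(m)})\mu_j(Z^{(m)})\ge m\sum_{r<n}\mu_r(Y)\mu_r(Z).
\end{equation}
We make one of these inequalities strict. Let $\Aff_j$ be the affine chart of the exceptional divisor of $X^{(m)}_j\to X^{(m)}_{j-1}$ with coordinates $y_l/\tau^j$; its origin is the next center. A valuation of slope $j/m$ extends to a component of the pulled back cycle. The center of the extension lies in $\Aff_j\smallsetminus\{0\}$ and projects to the original center in $B$.

Suppose first that $\dim Y_n\cap B=a-1$ and $\dim Z_n\cap B=b-1$. Choose discrete valuations centered at generic points of components of these dimensions, and let $m$ be a common denominator of their slopes. If $j/m$ is the slope for $Y$, then $\mu_j(Y^{(m)})<\mu_{j-1}(Y^{(m)})$ by Lemma~\ref{lem:sequence}(2). So the sequence of $Y^{(m)}$ is not constant on the $i$-th block. The same holds for $Z^{(m)}$, and the second inequality in \eqref{eq:kummer} is strict.

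Otherwise we may assume that $\dim Y_n\cap B\le a-2$. Choose a discrete valuation on $Z$ centered at $x$ and write its slope as $j/m$. Let $L\subseteq\Aff_j$ be the line over $x$. Then the strict transform of $Z^{(m)}$ meets $L\smallsetminus\{0\}$. The elements $u_1,u_2$ are part of a system of parameters of $\OOO_{Y_n,x}$, so any powers of them are analytically independent. Hence there is a discrete valuation on $Y$, centered at $x$, for which
\[
y_1^m/t^j=u_1^{m(i+1)-j}/u_2^{j-mi}
\]
is a unit with residue transcendental over $k$. Its extension is centered at the generic point of $L$, so the strict transform of $Y^{(m)}$ contains $L$. The points of $L\smallsetminus\{0\}$ are not affected by the later blowups and lie on only one exceptional component. By Proposition~\ref{prop:inequality} the first inequality in \eqref{eq:kummer} is strict.
\end{proof}

Serre's formula defines the product of properly intersecting cycles on $X$. It is associative as a consequence of vanishing; see \cite[Ch.~V]{Serre} and \cite[Proposition~3.6]{CT}. For a zero-cycle $C$, the number $e(\fa_n;C)$ is its degree.

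\begin{corollary}\label{cor:several}
Let $Y^1,\ldots,Y^r$ be cycles of positive dimension that intersect properly, and let $C$ be their product. Then
\[
e(\fa_n;C)\ge\sum_{i<n}\mu_i(Y^1)\cdots\mu_i(Y^r).
\]
\end{corollary}

\begin{proof}
We may assume that $k$ is infinite and that all factors have positive codimension. Let $r=2$ and $q=\dim C$. General elements $f_1,\ldots,f_q$ of $\fa_n$ generate a reduction on $C$ and are part of a system of parameters on $Y^2$. Thus $e(\fa_n;C)=\chi(Y^1,Y^2\cdot f_1\cdots f_q)$, and the claim follows from Theorem~\ref{thm:noether} and \eqref{eq:abel}. For $r>2$, the first $r-1$ factors intersect properly by the dimension inequality, and we conclude by induction and \eqref{eq:abel}.
\end{proof}

\begin{example}\label{ex:chain}
Let $d=4$ with regular parameters $z_1,\ldots,z_4$, and put $Y=V(z_3,z_4)$ and $Z=V(z_3-z_1^2,z_4-z_2^2)$. Then $\chi(Y,Z)=4$, and $Y_1\cap Z_1$ is a line in $E_1$. Following this line gives an infinite chain of common infinitely near points. So the restriction to chains on a regular curve cannot be omitted.
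\end{example}

\section{The Nullstellensatz}\label{sec:null}

\subsection{From ideals to multiplicities}

To deduce Theorem~\ref{thm:null} we need to know that $I\subseteq\fa_l$ forces $e(\fa_l;R/I)\ge l$ for unmixed $I$. Over a field this follows from Noether normalization. In mixed characteristic we use Witt vectors of tilts as a substitute, in the spirit of \cite{Ma}. The next lemma is modeled on the factorization of primitive elements in \cite{FF}.

Let $k$ be perfect of characteristic $p$ and $S=\Witt(k)[[w_1,\ldots,w_a]]$. For a perfect $k[[w]]$-algebra $C$, we view $\Witt(C)$ as an $S$-algebra via the Frobenius lift $w_i\mapsto w_i^p$, so that $w_i\mapsto[w_i]$. A $p$-complete and $p$-torsion-free $S$-algebra that is flat modulo $p$ is flat \cite[Tag~0912]{Stacks}. Call $\xi=(\xi_0,\xi_1,\ldots)\in\Witt(C)$ \emph{linear} if $\xi_0\in\sqrt{(w)C}$ and $\xi_1$ is a unit. If $C\to\kappa$ is a surjection onto a field that kills $w$, a linear element maps to a uniformizer of $\Witt(\kappa)$.

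\begin{lemma}\label{lem:split}
Let $\bar S=S/(g)$ be a domain of characteristic zero such that $m=\ord_pg(0)$ is finite, and let $\widetilde A$ be a finite extension domain of $\bar S$. There are a perfect faithfully flat $k[[w]]$-algebra $C$, linear elements $\xi^{(1)},\ldots,\xi^{(m)}\in\Witt(C)$ whose product divides $g$, and $S$-algebra maps $\widetilde A\to\Witt(C)/(\xi^{(i)})$.
\end{lemma}

\begin{proof}
We use the following facts from \cite[\S2.1]{CS}. Perfectoid rings are reduced. They are stable under products, under $p$-completed localizations, under $p$-completed quotients by compatible systems of $p$-power roots, and under completion at finitely generated ideals containing $p$. We also use Andr\'e's flatness lemma in the form \cite[Theorem~7.14]{BS}: every perfectoid ring has a $p$-completely faithfully flat perfectoid extension in which all monic polynomials split.

Call an $\bar S$-algebra \emph{admissible} if it is perfectoid, $(w)$-adically complete, and every system of parameters of $\bar S$ is a regular sequence on it. If an $\bar S$-algebra has perfectoid $p$-completion and one system of parameters is regular on it, then its $(w)$-adic completion is admissible by \cite[Corollary~8.5.3]{BH}.

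We start with the perfection $C$ of $k[[w]]$ and construct the factors one at a time. Suppose that $g=\xi^{(1)}\cdots\xi^{(j)}h$ in $\Witt(C)$ with $j<m$.

\emph{Step 1: an admissible algebra over $\Witt(C)/(h)$.}
For $\kappa$ as above, $h$ has valuation $m-j>0$ in $\Witt(\kappa)$, so the ideal $(h,p,w)$ is proper. Apply the flatness lemma to the $p$-completion of $\Witt(C)[p^{1/p^\infty}]$. This gives a perfectoid ring $B_0$, flat over $S$, in which $h$ has compatible $p$-power roots. Each root divides $g$ and is therefore a nonzerodivisor modulo $(w_1,\ldots,w_i)$ for every $i\ge0$. It follows that $w$ is a regular sequence on $B_0/(h^{1/p^\infty})$. The completion $B_1$ of this ring is admissible.

\emph{Step 2: extension to $\widetilde A$.}
Let $\mathfrak r$ be a minimal prime of $B_1$. The domain $B_1/\mathfrak r$ contains $\bar S$, and all monic polynomials over $\bar S$ split in it, so it receives an $\bar S$-algebra map from $\widetilde A$. Every element of $\mathfrak r$ is killed by an element outside $\mathfrak r$. By finite presentation we obtain a map $\widetilde A\to B_1/\Ann(u)$ for some $u\ne0$. The flatness lemma and completion embed $B_1$ into an admissible $B_2$ in which $u$ has compatible $p$-power roots.

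Following Gabber \cite[\S17.5]{GR}, let $B_3$ be the localization of $\prod_{r\ge0}B_2$ at $(u^{1/p^r})_r$. The diagonal map to $B_3$ kills $\Ann(u)$ because $B_2$ is reduced. If $(w)B_3=B_3$, a fixed power of $u$ would lie in $(w)^{p^r}B_2$ for all $r$, which is impossible. So $w$ is regular on $B_3$, and its completion $B$ is an admissible algebra over both $\Witt(C)/(h)$ and $\widetilde A$.

\emph{Step 3: tilting.}
Write $B=\Witt(B^\flat)/(\xi)$, where $\xi$ is a nonzerodivisor, $\xi_1$ is a unit, and $\xi_0$ lies in the Jacobson radical. The map $\Witt(C)\to B$ is induced by a map $C\to B^\flat$, and $\xi$ divides $h$ in $\Witt(B^\flat)$.

The element $\xi$ is linear. Otherwise $B^\flat$ would have a quotient domain $D$ in which $w=0$ and $\xi_0\ne0$. In $\Witt(D)$ the element $\xi$ would divide $p^m$ without being divisible by the prime element $p$. It would thus be a unit, which it is not.

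Since also $p^m\in(g,w)$, the ideals $(\xi,w)$ and $(p,w)$ of $\Witt(B^\flat)$ have the same radical. The first is generated by a regular sequence, and Koszul depth depends only on the radical. So $w$ is Koszul-regular, hence quasi-regular, on $B^\flat$. By \cite[Theorem~8.5.1, Corollary~8.5.3]{BH} the $(w)$-adic completion of $B^\flat$ is a balanced big Cohen--Macaulay $k[[w]]$-algebra, hence faithfully flat. It is perfect, and we take it as the new $C$, with $\xi^{(j+1)}=\xi$.
\end{proof}

\begin{lemma}\label{lem:loewy}
Let $(A,\n)$ be a complete Noetherian local ring with algebraically closed residue field $k$, all of whose associated primes have the same dimension. Then $\n^{e(\fa)}\subseteq\fa$ for every $\n$-primary ideal $\fa$.
\end{lemma}

\begin{proof}
If $P_i$ are the minimal primes and $l_i=\ell(A_{P_i})$, then $\prod P_i^{l_i}=0$ and $e(\fa)=\sum l_i\,e(\fa;A/P_i)$. So we may assume that $A$ is a domain of dimension $a>0$. Passing to a reduction, we may assume that $\fa=(w_1,\ldots,w_a)$.

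Let $S=k[[w]]$ or $S=\Witt(k)[[w]]$, according to whether $A$ contains a field, and let $\bar S$ be the image of $S$ in $A$. Let $r$ be the rank of $A$ over $\bar S$, and $\widetilde A$ the normalization of $\bar S$ in a normal hull $L$ of the fraction field of $A$. A composition series of $A\otimes_{\bar S}L$ gives $\bar S$-algebra maps $\sigma_1,\ldots,\sigma_r:A\to\widetilde A$ such that
\begin{equation}\label{eq:torsion}
\prod_{j=1}^r\bigl(f_j\otimes1-1\otimes\sigma_j(f_j)\bigr)\in A\otimes_{\bar S}\widetilde A
\quad\text{is $\bar S$-torsion}
\end{equation}
for all $f_1,\ldots,f_r\in\n$.

If $A$ contains a field, then $\bar S=S$ and $e(\fa)=r$. A balanced big Cohen--Macaulay $\widetilde A$-algebra $B$ exists by \cite{HH} and is faithfully flat over $S$. So $A\otimes_SB$ is torsion-free over $S$, and the product \eqref{eq:torsion} vanishes in it. Mapping $B$ to a field $\kappa$ in which $w=0$ shows that $f_1\cdots f_r=0$ in $(A/\fa)\otimes_k\kappa$.

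Otherwise $\bar S=S/(g)$ and $e(\fa)=mr$ with $m=\ord_pg(0)$. Choose $C$ and $\xi^{(i)}$ as in Lemma~\ref{lem:split}, and a surjection $C\to\kappa$ onto a field that kills $w$. Let $f_{ij}\in\n$ for $i\le m$ and $j\le r$. Lift the image of $\sigma_j(f_{ij})$ in $\Witt(C)/(\xi^{(i)})$ to $c_{ij}\in\Witt(C)$. It maps to zero in $\kappa$. After changing it by a multiple of $\xi^{(i)}$, it maps to zero in $\Witt(\kappa)$.

By \eqref{eq:torsion}, some $s_i\in S\smallsetminus(g)$ multiplies $\prod_j(f_{ij}-c_{ij})$ into the ideal $(\xi^{(i)})$ of $A\otimes_S\Witt(C)$. The $s_i$ are nonzerodivisors in this ring by flatness. Writing $g=h\prod\xi^{(i)}$, we conclude that
\[
h\prod_{i,j}(f_{ij}-c_{ij})=0 .
\]
Since $h$ maps to a unit of $\Witt(\kappa)$, the product of the $f_{ij}$ vanishes in the faithfully flat extension $(A/\fa)\otimes_{\Witt(k)}\Witt(\kappa)$ of $A/\fa$.
\end{proof}

\subsection{Arcs as regular curves}

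Let $R$ be complete with $k$ algebraically closed. Integral dependence can be tested on arcs. Indeed, if $f\in\m$ is not integral over an ideal $K$, then $K/f$ lies in a maximal ideal of $R[K/f]$ with residue field $k$. A curve through this point on which $f\ne0$ gives an arc with $v(K)>v(f)$.

Let $v:R\to V$ be an arc with $V$ complete, and $m=v(\m)$. Choose $t\in\m$ with $v(t)=m$ and a unit $u\in R[[T]]$ such that $t-uT^m$ maps to zero in $V$. Then
\[
\widetilde R=R[[T]]/(t-uT^m)
\]
is regular and free of rank $m$ over $R$, and the surjection $\widetilde R\to V$ defines a regular curve. From now on $\fa_l$ and $\mu_i$ refer to this curve, and a tilde denotes pullback to $\widetilde R$. The ideal $\fa_l$ is the inverse image of $\pi^lV$, and comparing colengths gives $\m\widetilde R=\fa_m$.

If $Y$ is the cycle of an unmixed ideal $I$ with $\dim R/I>0$, then
\begin{equation}\label{eq:two-sums}
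\sum_{i<m}\mu_i(\widetilde Y)=m\,e(R/I),\qquad\sum_{i\ge0}\mu_i(\widetilde Y)\ge v(I).
\end{equation}
The first relation is Lemma~\ref{lem:sequence}(1). For the second, let $1\le l\le v(I)$. Then $I\widetilde R\subseteq\fa_l$, and Lemma~\ref{lem:loewy} for $\widetilde R/I\widetilde R$ gives $e(\fa_l;\widetilde Y)\ge l$.

\begin{proof}[Proof of Theorem~\ref{thm:null}]
If $R/I$ has dimension zero, then $J=0$ and $s=\ell(R/I)$, and the assertion is clear. So we may assume that the cycles $Y,Z$ of $I,J$ have positive dimension, and that $R$ is complete with $k$ algebraically closed. We must show that $v(I+J)\le sm$ for every arc $v$ as above.

The sequences $\mu_i=\mu_i(\widetilde Y)$ and $\nu_i=\mu_i(\widetilde Z)$ are nonincreasing. By symmetry we may assume that $\nu_i\ge1$ whenever $\mu_i\ge1$. Theorem~\ref{thm:noether} for $\widetilde R$ and all $n$, Chebyshev's inequality, and \eqref{eq:two-sums} give
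\[
m\chi\ge\sum_{i<m}\mu_i\nu_i+\sum_{i\ge m}\mu_i\ge me_1e_2+v(I)-me_1 .
\]
Thus $v(I+J)\le v(I)\le sm$.

Since $s\le\chi$, we get $\m^\chi\subseteq\overline{I+J}$. The Brian\c con--Skoda theorem \cite{LS} gives $\m^{d\chi}\subseteq I+J$. Finally, $\ell(R/(I+J))\le e(I+J)\le e(\m^\chi)=\chi^d$ because $R$ is Cohen--Macaulay.
\end{proof}

For affine space over a field, the next result follows from the theory of Chow equations in \cite{Kollar}.

\begin{theorem}\label{thm:bezout}
Let $I_1,\ldots,I_r\subseteq\m$ be unmixed ideals of a regular local ring with $\height(\sum I_j)=\sum\height I_j$. Let $C=\sum m_WW$ be the product of their cycles, and let $P_W$ be the prime ideal of $W$. Then
\[
\prod_WP_W^{\,m_We(W)}\subseteq\overline{I_1+\cdots+I_r}.
\]
\end{theorem}

\begin{proof}
As before, we may assume that all $R/I_j$ have positive dimension and that $R$ is complete with $k$ algebraically closed. Let $v$ be an arc. Among the multiplicity sequences of the $r$ pulled back cycles, one has the smallest support. So Corollary~\ref{cor:several} and \eqref{eq:two-sums} give
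\[
\sup_ne(\fa_n;\widetilde C)\ge\min_jv(I_j).
\]
It remains to show that $e(\fa_n;\widetilde W)\le e(W)\,v(P_W)$. If $W$ is the closed point, both sides equal $m$. Otherwise choose $t$ general in the construction of $\widetilde R$. Since $\widetilde R/(T)=R/(t)$, we then have
\[
\mu_i(\widetilde W)\le e(\widetilde W)\le e(W\cdot t)=e(W).
\]
If $\mu_i(\widetilde W)>0$, every hypersurface containing $\widetilde W$ passes through $x_0,\ldots,x_i$, so $v(P_W)>i$. Now Lemma~\ref{lem:sequence}(1) gives the claim.
\end{proof}

\begin{remark}\label{rem:exact}
It is natural to ask whether $\m^\chi\subseteq I+J$ in Theorem~\ref{thm:null}. This holds if $J$ is generated by a regular sequence, by Lemma~\ref{lem:loewy} for $R/I$. It also holds if $R$ contains a field, by the same lemma for the diagonal ideal of $R/I\mathbin{\widehat\otimes}_kR/J$. We have neither a proof nor a counterexample in general. For the exponent $s$ the integral closure is needed, as the ideals $(x^2)$ and $(y^2)$ in the plane show.
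\end{remark}

\begin{example}\label{ex:sharp}
Let $x,y,z_3,\ldots,z_d$ be regular parameters, $e_1\ge e_2\ge1$, and $r\ge1$. The ideals
\[
I=\bigl(y(y+x)^{e_1-1}\bigr),\qquad J=\bigl((y-x^{r+1})x^{e_2-1},z_3,\ldots,z_d\bigr)
\]
have multiplicities $e_1,e_2$ and $\chi=e_1e_2+r$, so $s=e_1+r$. On the regular curve $V(y-x^{r+1},z_3,\ldots,z_d)$ we have $v(\m)=1$ and $v(I+J)=e_1+r$. Hence $\m^{s-1}\not\subseteq\overline{I+J}$. For $\chi=e_1e_2$ the same conclusion holds with $I=(y^{e_1})$ and $J=(x^{e_2},z_3,\ldots,z_d)$. Smaller values of $\chi$ do not occur by Theorem~\ref{thm:noether}.
\end{example}

\end{document}
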